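\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
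\newcommand{\cZ}{\mathcal Z}

\title{Compactness of balanced metrics on twisted Higgs sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a connected projective manifold of dimension $n$, and fix a hermitian holomorphic vector bundle $M$ on $X$. A \emph{twisted Higgs sheaf} $(E,\phi)$ is a torsion-free coherent sheaf $E$ together with a morphism
\[\phi\colon M\otimes E\to E.\]
We ask for no positivity of $M$ and no integrability of $\phi$. So this includes sheaves without a Higgs field, the Higgs bundles of Hitchin \cite{Hi} and Simpson \cite{Si} (where $M=TX$), and Vafa--Witten pairs (where $M=K_X^{-1}$). The set $\Sing E$ where $E$ is not locally free has codimension at least two. A \emph{hermitian metric} on $E$ will mean a smooth one over $X\setminus\Sing E$ for which local sections of $E$ and of $E^*$ have bounded norm near every point of $X$.

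Let $L$ be a hermitian line bundle such that $\omega=\frac{i}{2\pi}F_L$ is a K\"ahler form, with scalar curvature $S$ of average $\overline S$. Writing $K_h=\frac{i}{2\pi}\Lambda F_h$, we take the Hitchin equation in the form
\begin{equation}\label{eq:hitchin}
K_h+[\phi,\phi^*]=\tau\Id,\qquad \tau:=\frac{\mu(E)}{\Vol(X)}-\frac12(S-\overline S).
\end{equation}
A conformal change of $h$ makes the right hand side constant, and a coupling constant can be absorbed into the metric on $M$. By the Hitchin--Kobayashi correspondence \cite{ACGP,BS,D1,Hi,Si,UY}, solutions are tied to slope polystability.

Balanced metrics are the finite dimensional counterpart of these solutions. Suppose $E$ has rank $r$ and Hilbert polynomial $P$, and that $E(k)=E\otimes L^k$ is globally generated without higher cohomology. Put
\[\chi=\frac{P(k)}{r\Vol(X)},\qquad B_k(h)=\sum_i t_i\,(\cdot,t_i),\]
where $(t_i)$ is an $L^2$-orthonormal basis of $H^0(E(k))$.

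\begin{definition}\label{def:balanced}
A hermitian metric $h$ on $(E,\phi)$ is \emph{balanced at level $k$} if
\begin{equation}\label{eq:balanced}
B_k(h)=\chi\left(\Id-k^{-1}[\phi,\phi^*]\right).
\end{equation}
In general, the \emph{defect} of $h$ at level $k$ is $\sup\left|k(\chi^{-1}B_k(h)-\Id)+[\phi,\phi^*]\right|_h$.
\end{definition}

For $\phi=0$ this is the notion of Donaldson \cite{D2} and Wang \cite{W1}. In general it is an exact form of the equation proposed by Donagi--Wijnholt \cite[\S3.3]{DW}. It also covers the balanced metrics of Garcia-Fernandez--Ross \cite{GFR} (see Appendix \ref{app}).

The existence of balanced metrics is governed by Gieseker stability, which is weaker than slope stability and leads to a different moduli space. The basic question is what these metrics do as $k$ tends to infinity. Earlier answers assume either that they converge, or that \eqref{eq:hitchin} already has a smooth solution on $E$. We answer it with neither assumption, and we allow the sheaf to vary with $k$.

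Say that $(E_j,\phi_j)$ \emph{converges} to $(G,\psi)$ if they can be identified with the fibres of a flat algebraic family over points $t_j\to t_\infty$ (in the classical topology). Such a family is locally trivial near any point at which $G$ is locally free. So it makes sense to ask whether metrics on the $E_j$ converge there.

\begin{theorem}\label{thm:compact}
Let $(E_j,\phi_j)$ be slope semistable twisted Higgs sheaves with the same Hilbert polynomial, such that for each $p$ the sequence $\tr\phi_j^p\in H^0((M^*)^{\otimes p})$ is bounded. Let $h_j$ be hermitian metrics on $E_j$ whose defects at levels $k_j\to\infty$ tend to zero. Then the following hold along a subsequence.
\begin{enumerate}
\item The pairs $(E_j,\phi_j)$ converge to a twisted Higgs sheaf $(G,\psi)$, in such a way that the $h_j$ converge locally uniformly on $X\setminus\Sing G$.
\item The limit extends to a hermitian metric on $G^{**}$ which solves the Hitchin equation, and $(G^{**},\psi)$ is slope polystable.
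\item If each $h_j$ is balanced at level $k_j$, the convergence is in $C^\infty_{loc}(X\setminus\Sing G)$.
\end{enumerate}
\end{theorem}

The bound on the traces is necessary for (1). Nothing is assumed about the curvature of $h_j$ or the norm of $\phi_j$.

Our second result computes the limit. For $(E,\phi)$ slope semistable, let $\Gr E$ be the graded object of a filtration by invariant subsheaves whose quotients are torsion-free and slope stable of slope $\mu(E)$. Put
\[\Sigma(E)=\Sing(\Gr E),\qquad \cZ(E)=[(\Gr E)^{**}/\Gr E],\]
where brackets denote the associated cycle of codimension two. For $\phi=0$, the pair $((\Gr E)^{**},\cZ(E))$ is the image of $E$ under the map from the Gieseker to the Uhlenbeck compactification \cite{GSTW,Li}.

\begin{theorem}\label{thm:identify}
In Theorem \ref{thm:compact}, suppose that $(E_j,\phi_j)$ converges to a slope semistable $(E,\phi)$. Then every limit $(G,\psi)$ as in that theorem satisfies
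\[G^{**}\simeq(\Gr E)^{**},\qquad \Sing G=\Sigma(E),\qquad [G^{**}/G]=\cZ(E),\]
the isomorphism respecting the Higgs fields. If the $h_j$ are balanced, the whole sequence of Chern connections and Higgs fields converges modulo unitary gauge, in $C^\infty_{loc}(X\setminus\Sigma(E))$. The limit is given by the solution of \eqref{eq:hitchin} on $(\Gr E)^{**}$, which is unique up to automorphism.
\end{theorem}

\begin{corollary}\label{cor:fixed}
A Gieseker polystable $(E,\phi)$ has balanced metrics $h_k$ for all large $k$. Modulo gauge they converge, smoothly away from $\Sigma(E)$, to the solution of the Hitchin equation on $(\Gr E)^{**}$. If $(E,\phi)$ is slope stable, then suitable constant multiples of the $h_k$ themselves converge in $C^\infty_{loc}(X\setminus\Sing E)$ to a solution.
\end{corollary}

Thus the limit $k\to\infty$ carries out the passage from Gieseker's moduli to Uhlenbeck's. Bubbling does occur, even for a fixed vector bundle (Example \ref{ex}). At no point do we use the existence of solutions of \eqref{eq:hitchin}. So for integral K\"ahler classes, Corollary \ref{cor:fixed} derives the existence theorems of Donaldson--Uhlenbeck--Yau, Hitchin--Simpson and Bando--Siu from finite dimensional stability.

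\subsection{Proofs and techniques}
The two standard tools are unavailable. The Bergman expansion needs bounds on the derivatives of $h_j$, which is what we have to prove. Uhlenbeck's theorem needs a bound on the energy, and there is none. For instance, on the ideal sheaf of a point in a surface, a balanced metric has curvature of order $|z|^{-2}$, which is not in $L^2$.

We use instead two one-sided estimates for $B_k(h)$ that hold for every metric. When $h$ is balanced, they say that the squared norms of holomorphic sections of $E(m)$ \emph{and} of $E^*(m)$ are almost subsolutions for one step $e^{\Delta/k}$ of the heat semigroup. Iterating about $k$ times gives sup bounds and $L^1$-compactness at each fixed level $m$. The Higgs field is absorbed by treating $s,\phi s,\phi^2s,\dots$ together. A sharp mean value inequality and a dimension count show that the limits have full rank on most of $X$.

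We then pair sections of $E_j(m)$ with sections of $E_j^*(m)$. These pairings are holomorphic matrices of fixed size, and the image of their limit is $G$. The two upper bounds now control $h_j$ from both sides, and the two differential inequalities combine into the Hitchin equation. Smooth convergence comes from an interior regularity theorem for the nonlocal equation \eqref{eq:balanced} which is uniform in $k$.

\subsection{Comparison with Other Work}
For $\phi=0$, Wang \cite{W1} proved Donaldson's conjecture \cite{D2} relating balanced metrics to Gieseker stability (see also \cite{PS}). Hashimoto--Keller \cite{HK2} extended this to torsion-free sheaves. Wang \cite{W2} proved convergence on a slope stable bundle by perturbing its Hermitian--Einstein metric. That this cannot hold for all Gieseker stable bundles is discussed in the numerical work \cite{ABO}. The papers \cite{GFR} and \cite{GKR} bring in the Higgs field. They show that \emph{if} balanced metrics converge then the limit solves the Hitchin equation. The former also assumes that $M$ is globally generated and that the sequence is ``weakly geometric''. A proof of the Donaldson--Uhlenbeck--Yau theorem through Fubini--Study metrics is given in \cite{HK1}, conditional on a uniform estimate. To our knowledge, Theorems \ref{thm:compact} and \ref{thm:identify} are new even for $\phi=0$.

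Corollary \ref{cor:fixed} is the analogue for balanced metrics of the Bando--Siu conjecture on the Yang--Mills flow; for the latter see \cite{DaW,JZ,Sib,SW}. Li \cite{Li} and Greb--Sibley--Toma--Wentworth \cite{GSTW} realise Uhlenbeck limits as flat limits by taking limits of holomorphic sections (see \cite{DS,Zh} for related arguments). We borrow this idea, but in the opposite order, since we must construct the sheaf before we have a limiting connection.

Other ingredients also have a history. The two estimates for $B_k$ are versions of Tian's peak section argument \cite{Ti} and of the mean value argument in \cite{Be}. The comparison of such kernels with the heat operator goes back to Donaldson \cite{D3}, and the use of two one-sided limits is in the spirit of Barles--Souganidis \cite{BaS}. Proposition \ref{prop:exist} adapts \cite{W1} and \cite[\S3]{GFR}, and is included to make the paper self-contained. The comparison of two flat limits follows Langton \cite{La}. For $\phi=0$, the invariance of $(\Gr E)^{**}$ and $\cZ(E)$ under this comparison is known \cite{GSTW,Zh}.

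We obtain no rate of convergence. Our only information about the metrics along $\Sigma(E)$ is the topological statement in Proposition \ref{prop:charge}.

\subsection{Organization}
Conventions are fixed in \S\ref{sec:prelim}, and balanced metrics are constructed in \S\ref{sec:exist}. The two basic inequalities are proved in \S\ref{sec:asymp}. The first two parts of Theorem \ref{thm:compact} occupy \S\ref{sec:limits}, and the third \S\ref{sec:smooth}. The limit is identified in \S\ref{sec:identify}.

\section{Twisted Higgs sheaves}\label{sec:prelim}

\subsection{Conventions}
If $e$ is a local holomorphic frame of $L$, we write $|e|^2=e^{-\varphi}$ and
\[\Delta=\varphi^{a\bar b}\partial_a\partial_{\bar b},\qquad S=-\Delta\log\det(\varphi_{a\bar b}),\qquad dV=\frac{\omega^n}{n!}=\pi^{-n}\det(\varphi_{a\bar b})\,d\mathrm{Leb}.\]
Integrals are taken against $dV$ unless another measure is shown. The distance $d$ is normalised to be Euclidean when $\varphi=|z|^2$. We set $\deg E=\int c_1(E)\,\omega^{n-1}/(n-1)!$ and $\mu=\deg/\rk$. Then $\int_X\tau=\mu(E)$, and Riemann--Roch gives
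\begin{equation}\label{eq:chi}
\chi=k^n\left(1+k^{-1}(\tau+S/2)+O(k^{-2})\right).
\end{equation}
A holomorphic section of a hermitian bundle with mean curvature $K$ satisfies
\begin{equation}\label{eq:bochner}
\Delta|s|^2=|\nabla s|^2-(Ks,s).
\end{equation}

An orthonormal basis of a fibre of $M$ turns $\phi$ into endomorphisms $\phi_a$, and $[\phi,\phi^*]=\sum[\phi_a,\phi_a^*]$. For $v$ in $E$, or in its tensor product with a hermitian bundle, put $|\phi v|^2=\sum|\phi_av|^2$ and $|\phi^*v|^2=\sum|\phi_a^*v|^2$. Thus
\[([\phi,\phi^*]v,v)=|\phi^*v|^2-|\phi v|^2.\]
We give $E^*$ the transposed field, for which $[\phi^t,\phi^{t*}]=-[\phi,\phi^*]^t$. The iterates of $\phi$ are written $\phi^p\colon E\to E\otimes(M^*)^{\otimes p}$. A subsheaf $F$ is \emph{invariant} if $\phi(M\otimes F)\subset F$. Slope and Gieseker (semi, poly)stability are defined as usual, using invariant subsheaves only.

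\subsection{Two finiteness properties}

\begin{lemma}[cf.\ \cite{Ni}]\label{lem:bounded}
The sheaves $E$ underlying slope semistable twisted Higgs sheaves with Hilbert polynomial $P$ form a bounded family. So do their duals.
\end{lemma}
\begin{proof}
Choose $b$ so that $M\otimes L^b$ is globally generated. A nonzero proper term $F$ of the Harder--Narasimhan filtration of $E$ is not invariant, so there is a nonzero map $F\to(E/F)(b)$. Hence consecutive Harder--Narasimhan slopes differ by at most $b\deg L$. This bounds $\mu_{\max}(E)$, and boundedness follows from Maruyama's theorem \cite[Theorem 3.3.7]{HL}. The duals are then kernels of maps between finitely many fixed bundles.
\end{proof}

Fix $N=2^r-1$. Given a metric $h$, define
\[\tilde v=(v,\phi v,\dots,\phi^{N-1}v)\in E\otimes\bigoplus_{p<N}(M^*)^{\otimes p},\qquad |v|_{\tilde h}=|\tilde v|_h.\]

\begin{lemma}\label{lem:NH}
We have $|\phi\tilde v|\le C|\tilde v|$, where $C$ depends only on $r$, $\rk M$ and a bound for $\tr\phi^p$ with $p\le N$. In particular $C$ is independent of $h$.
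\end{lemma}
\begin{proof}
This is the argument of Procesi \cite{Pr}. Consider the algebra generated by generic $r\times r$ matrices and the traces of nonempty words in them. Let $I$ be the ideal generated by these traces. By Cayley--Hamilton, $Y^r\in I$ for every polynomial $Y$ in the matrices with no constant term. By the Nagata--Higman theorem, every word of length $N$ then lies in $I$. Taking homogeneous parts, such a word is a combination of shorter words, with coefficients that are universal polynomials in the traces of words of length at most $N$. Hence $|\phi^Nv|\le C|\tilde v|$.
\end{proof}

\section{Gieseker Stability and Existence}\label{sec:exist}

\begin{proposition}\label{prop:exist}
A Gieseker polystable twisted Higgs sheaf has a balanced metric at every sufficiently large level.
\end{proposition}
\begin{proof}
The stable summands share the same $\chi$. Taking orthogonal sums, we may assume that $(E,\phi)$ is stable. Let $\mathbf 1_F$ be $0$ if $F$ is invariant and $1$ otherwise. By \cite[Theorem 3.8]{GFR} there is a $C$ such that for large $k$, and all $F\subset E$ with $0<\rk F<r$,
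\begin{equation}\label{eq:LP}
\frac{h^0(F(k))}{\rk F}<\frac{P(k)}{r}+C\mathbf 1_Fk^{n-1}.
\end{equation}
Local freeness plays no role in this. Saturated subsheaves with slope bounded below form a bounded family, and the rest are handled by the Le Potier--Simpson estimate as in \cite[Theorem 4.4.1]{HL}. We also require that $r^3Ck^{n-1}\le P(k)$.

An inner product $g$ on $V=H^0(E(k))$ induces a quotient metric $h_g$ on $E(k)$, and hence on $E$. The $h_g$ are hermitian metrics in our sense, and any two are uniformly equivalent. Moreover $|\phi|_{h_g}$ is bounded, because $\phi$ lifts locally to $V\otimes\cO_X$. Fix $g_0$ and put $h_0=h_{g_0}$. For $h$ uniformly equivalent to $h_0$ set
\[\mathcal D(g,h)=\log\det(g_0^{-1}g)+\chi\int_X\left(\tr(h_g^{-1}h)-\log\det(h_0^{-1}h)+k^{-1}|\phi|_h^2\right).\]
This is unchanged when $g$ and $h$ are scaled by the same constant. Note that $\tr(h_g^{-1}h)=\sum|t_i|_h^2$ for a $g$-orthonormal basis. Along a geodesic in the pair $(g,h)$, this term and $|\phi|_h^2$ are positive sums of exponentials and the other terms are affine. So $\mathcal D$ is jointly convex.

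For fixed $g$, the integrand is a proper function of $h(x)$ with positive definite Hessian. It therefore has a unique minimiser $h(g)$, which is smooth in $x$ and satisfies
\begin{equation}\label{eq:pointwise}
h_g^{-1}h=\Id-k^{-1}[\phi,\phi^{*}].
\end{equation}
Comparing with the value at $h_g$ shows that $h(g)$ is uniformly equivalent to $h_g$. The function $\mathcal D(g)=\mathcal D(g,h(g))$ is convex. If $g$ minimises it, then $g$ also minimises $\mathcal D(\cdot,h(g))$, so $g$ is $\chi$ times the $L^2$-metric of $h=h(g)$. Then $B_k(h)=\chi h_g^{-1}h$, and \eqref{eq:pointwise} says that $h$ is balanced. So it suffices to show that $\mathcal D$ has positive slope at infinity along each geodesic ray from $g_0$ with constant determinant.

Let $a_i$ be the eigenvalues of $h_g^{-1}h$. We have $|\phi|^2_{h_g}\le(\max a_i/\min a_i)|\phi|_h^2$ and $|\log a|\le a-\log a$. Hence
\begin{equation}\label{eq:lower}
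\mathcal D(g)\ge\log\det(g_0^{-1}g)+\chi\int_X\left(-\log\det(h_0^{-1}h_g)+\log^+(k^{-1}|\phi|_{h_g}^2)\right).
\end{equation}
Write the ray as $g_t=\operatorname{diag}(e^{tw_i})$, with the $w_i$ not all equal. Let $U_w\subset V$ be spanned by the basis vectors with $w_i\le w$, and let $F_w\subset E$ be the saturation of the subsheaf they generate. At a general point, choose from the values of the basis vectors a basis of the fibre adapted to the flag $(F_w)$. In this basis $h_{g_t}$ is comparable, uniformly in $t\geq0$, to the diagonal metric with the corresponding entries $e^{tw_i}$.

By dominated convergence, the first two terms of \eqref{eq:lower} together have slope $\int_{\mathbb R}(P(k)\rk F_w/r-\dim U_w)\,dw$. Suppose $F_w$ is constant and not invariant for $w\in[a,b)$. Then $|\phi|^2_{h_{g_t}}$ grows at least like $e^{t(b-a)}$ at a general point. By Fatou's lemma the last term of \eqref{eq:lower} has slope at least $(b-a)P(k)/r$. There are fewer than $r$ maximal intervals of this kind, so
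\[\liminf_{t\to\infty}\frac{\mathcal D(g_t)}t\ge\int_{\mathbb R}\left(\frac{P(k)}r\rk F_w-\dim U_w+\frac{P(k)}{r^2}\mathbf 1_{F_w}\right)dw.\]
The integrand vanishes when $U_w$ is $0$ or $V$. Otherwise it is positive: this is clear if $F_w=E$, and follows from \eqref{eq:LP} if not.
\end{proof}

\section{The Balanced Condition and the Heat Operator}\label{sec:asymp}

\subsection{Heat-like operators}

\begin{definition}
A sequence $Q_k$ of integral operators on $X$ is \emph{heat-like with potential} $a\in C^0(X)$ if
\[Q_k=e^{\Delta/k}+k^{-1}R_k,\]
where the $R_k$ are uniformly bounded both on $L^1$ and for the sup norm, and $R_ku\to au$ in $L^1$ for every $u\in L^1$.
\end{definition}

For each $x\in X$, choose holomorphic coordinates $z$ centred at $x$ and a frame $e$ of $L$ such that $\varphi=|z|^2+O(|z|^4)$. These choices, and similar ones below, are made measurably in $x$ and with uniform bounds on a small ball $\mathbb D=\{|z|<\delta_0\}$. Put
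\[\gamma_k=(k/\pi)^ne^{-k|z|^2}d\mathrm{Leb},\qquad\theta=k(\varphi-|z|^2)-\log\det(\varphi_{a\bar b}),\]
so that $k^ne^{-k\varphi}dV=e^{-\theta}\gamma_k$. Given uniformly smooth functions $\beta=\beta_x=O(|z|^2)$ and a constant $C_0$, define
\[Q_k^\pm u(x)=\left(\frac{\chi}{k^n}\right)^{\pm1}\int_{\mathbb D}u\,e^{\beta\mp\theta}\gamma_k+C_0e^{-k/C_0}\int_Xu.\]

\begin{lemma}\label{lem:heatlike}
If $b(x):=(\Delta\beta_x)(x)$ is continuous, then $Q_k^\pm$ is heat-like with potential $b\pm\tau$.
\end{lemma}
\begin{proof}
We have $\theta=O(k|z|^4+|z|^2)$ and $d^2=|z|^2+O(|z|^4)$. So for $\delta_0$ small, the kernel of $Q_k^\pm$ differs from $k^ne^{-kd^2}$ by $O(k^{n-1}e^{-kd^2/4}+k^{-2})$. By the short time expansion of the heat kernel, the same is true of the kernel of $e^{\Delta/k}$. Thus the kernel of $R_k$ is $O(k^ne^{-kd^2/4}+k^{-1})$. This gives the two uniform bounds, and shows that $R_ku-uR_k1\to0$ uniformly when $u$ is continuous.

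The two summands of $\theta$ have $\gamma_k$-integrals $-S(x)/2k$ and $S(x)/k$, and $\beta$ has integral $b(x)/k$, all up to $O(k^{-3/2})$. With \eqref{eq:chi} this gives $R_k1\to b\pm\tau$ uniformly. Continuous functions are dense in $L^1$, so the lemma follows.
\end{proof}

\begin{lemma}\label{lem:sub}
Let $Q_k$ be heat-like with potential $a$, and let $k=k_j\to\infty$. Suppose that $u_j\ge0$ are bounded measurable functions, defined on sets $X_j$ of full measure, with
\[u_j+k^{-1}f_j\le Q_ku_j\quad\text{on }X_j.\]
\begin{enumerate}
\item If $f_j\ge-Cu_j$, then $\sup u_j\le C'\int u_j$ and $\int f_j\le C'\int u_j$ for large $j$.
\item If $u_j\le C$ and $f_j\ge-C$, then a subsequence converges in $L^1$ to some $u$. If $u$ is continuous near $x$, then $\limsup u_j(x_j)\le u(x)$ whenever $x_j\in X_j$ tends to $x$.
\item If in (2) we have $f_j\ge g_j$ on an open set, with $g_j\to g$ in $L^1_{loc}$, then $\Delta u+au\ge g$ there in the sense of distributions.
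\end{enumerate}
\end{lemma}
\begin{proof}
(1) We have $u_j\le e^{\Delta/k}u_j+C_1k^{-1}\sup u_j$. Iterating gives, for $t\in k^{-1}\mathbb N$ with $0<t\le1$,
\[u_j\le e^{t\Delta}u_j+C_1t\sup u_j\le C_2t^{-n}\int u_j+C_1t\sup u_j.\]
We may assume $C_1\geq 1$, and choose $t$ with $\frac14\le C_1t\le\frac12$. The second estimate follows by integrating the hypothesis.

(2) The same iteration gives $u_j\le e^{t\Delta}u_j+C_3t$. Since $u_j-e^{t\Delta}u_j$ has integral zero, its $L^1$-norm is $O(t)$. The operator $e^{t\Delta}$ is smoothing, so $(u_j)$ is precompact in $L^1$. Moreover $\limsup u_j(x_j)\le e^{t\Delta}u(x)+C_3t$ for each $t>0$, and we let $t\to0$.

(3) For a test function $\zeta\ge0$ we have $\int\zeta g_j\le\int u_j\,k(e^{\Delta/k}-1)\zeta+\int\zeta R_ku_j$. Now pass to the limit.
\end{proof}

\subsection{The two inequalities}

\begin{proposition}\label{prop:submean}
Let $W$ be a hermitian holomorphic vector bundle and $A$ a hermitian line bundle. There are heat-like operators $Q_k^\pm$ with potentials $K_A+nc_W\pm\tau$, where $c_W$ depends only on $W$ and $c_{\cO}=0$, such that the following holds for large $k$. Let $(E,\phi)$ have Hilbert polynomial $P$, and let $h$ be any hermitian metric of defect at most $\varepsilon$ at level $k$. Then on $X\setminus\Sing E$,
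\begin{align}
|s|^2+k^{-1}\left(|\phi^*s|^2-|\phi s|^2-\varepsilon|s|^2\right)&\le Q_k^+|s|^2,&&s\in H^0(E\otimes W\otimes A),\label{eq:plus}\\
|\xi|^2+k^{-1}\left(|\phi^{t*}\xi|^2-|\phi^t\xi|^2-\varepsilon|\xi|^2\right)&\le Q_k^-|\xi|^2,&&\xi\in H^0(E^*\otimes W\otimes A).\label{eq:minus}
\end{align}
\end{proposition}
\begin{proof}
Fix $x$. On $\mathbb D$ choose a holomorphic frame of $A$ of squared norm $e^{-\alpha}$ with $\alpha=O(|z|^2)$, and one of $W$ with Gram matrix $\Id+O(|z|^2)$. Let $s_\nu$ be the components of $s$ in the product frame; they are local sections of $E$. With $\beta=\alpha+c_W|z|^2$ we have $\sum|s_\nu|^2\le e^\beta|s|^2$, with equality at $x$. The same holds for $\xi$. We take the operators of Lemma \ref{lem:heatlike} for this $\beta$ and a large $C_0$.

Tensor the dual frame of $(W\otimes A)^*$ with $e^k$ and cut it off near $\partial\mathbb D$. Its $\bar\partial$ is exponentially small. H\"ormander's estimate and a small linear correction give $\sigma_\nu\in H^0((W\otimes A)^*\otimes L^k)$ that agree with the cut-off sections at $x$, and agree with them up to $O(e^{-k/C})$ on all of $X$. These sections do not depend on $E$. The contraction $t_\nu=\langle s,\sigma_\nu\rangle\in H^0(E(k))$ equals $s_\nu e^k$ at $x$, and
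\[\chi\sum_\nu\|t_\nu\|^2\le Q_k^+|s|^2(x).\]
Every $t\in H^0(E(k))$ satisfies $(B_k^{-1}t,t)(x)\le\|t\|^2$. Write $B_k=\chi(\Id-Y)$. Since $\Id-Y>0$,
\[\chi B_k^{-1}\ge\Id+Y\ge\Id+k^{-1}([\phi,\phi^*]-\varepsilon).\]
This proves \eqref{eq:plus}.

For \eqref{eq:minus}, let $t=t_0e^k\in H^0(E(k))$ have unit norm. The function $\xi_\nu(t_0)$ is holomorphic on $\mathbb D$. The mean value property and Cauchy--Schwarz give
\[\gamma_k(\mathbb D)^2|\xi_\nu(t_0)(x)|^2\le\int_{\mathbb D}|t_0|^2e^{-\theta}\gamma_k\int_{\mathbb D}|\xi_\nu|^2e^\theta\gamma_k\le k^n\int_{\mathbb D}|\xi_\nu|^2e^\theta\gamma_k.\]
The supremum of $|\xi_\nu(t_0)(x)|^2$ over such $t$ is $(B_k^t\xi_\nu,\xi_\nu)(x)$, and
\[B_k^t\ge\chi\left(\Id+k^{-1}([\phi^t,\phi^{t*}]-\varepsilon)\right).\]
Now sum over $\nu$ and use $\gamma_k(\mathbb D)=1-O(e^{-k/C})$.
\end{proof}

\section{Construction of the limit}\label{sec:limits}

We take up the hypotheses of Theorem \ref{thm:compact}, and pass to subsequences without comment. By Lemma \ref{lem:bounded} we may assume that the $E_j^*$ have a common Hilbert polynomial $P'$. There is also an $m_0$ such that $E_j(m)$ and $E_j^*(m)$ are globally generated without higher cohomology for all $m\ge m_0$.

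\subsection{Limits of sections}
For each $m\ge m_0$, identify $H^0(E_j(m))$ with $V_m=\CC^{P(m)}$ by means of an $L^2(\tilde h_j)$-orthonormal basis. Write $s_j$ for the section corresponding to $s\in V_m$. Apply \eqref{eq:plus} to $\tilde s_j$, with $A=L^m$. Lemmas \ref{lem:NH} and \ref{lem:sub}(1) give, for large $j$,
\begin{equation}\label{eq:sup}
\sup|\tilde s_j|^2+\int_X|\phi_j^*\tilde s_j|^2\le C_m|s|^2.
\end{equation}
In particular $|\phi_js_j|$ is bounded. So Lemma \ref{lem:sub}(2) applies to both $|\tilde s_j|^2$ and $|s_j|^2$. By polarization and a diagonal argument, we may assume that for every $m$ the hermitian forms $s\mapsto|\tilde s_j(x)|^2$ and $s\mapsto|s_j(x)|^2$ on $V_m$ converge, in $L^1$ and almost everywhere. Call the limits $\tilde\Theta_m(x)$ and $\Theta_m(x)$. They have rank at most $r$, and $\int_X\tilde\Theta_m=\Id$.

We do the same for $(E_j^*,\phi_j^t,h_j^*)$, using \eqref{eq:minus}. This gives spaces $V'_m$, sections $\xi_j$ for $\xi\in V'_m$, and forms $\Theta'_m$.

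\begin{proposition}\label{prop:rank}
The volume of the set where $\Theta_m$ has rank less than $r$ tends to zero as $m\to\infty$. The same holds for $\Theta'_m$.
\end{proposition}
\begin{proof}
We first show that
\begin{equation}\label{eq:sharp}
\tilde\Theta_m\le(1+o(1))m^n\Id\quad\text{almost everywhere, uniformly as }m\to\infty.
\end{equation}
Let $u=\tilde\Theta_m(s,s)$ with $|s|=1$. Fix $x$, and let $f\in C^\infty(X)$ equal $m\varphi$ on the ball $\mathbb D$ about $x$. Apply \eqref{eq:plus} with the metric of $A=L^m$ multiplied by $e^f$, so that $K_A=0$ on $\mathbb D$. By Lemma \ref{lem:sub}(3), the function $v=e^fu$ satisfies $\Delta v\ge-Cv$ on $\mathbb D$, with $C$ \emph{independent of $m$}.

Let $J(\rho)$ be the integral of $v$ over the geodesic ball $B(x,\rho)$. Testing against $(\rho^2-d^2)_+$ gives $\rho J'\ge(2n-C\rho^2)J$. Hence, if $x$ is a Lebesgue point, $J(\rho)\ge e^{-C\rho^2}u(x)\rho^{2n}/n!$. Given $\epsilon>0$, choose $\rho_0$ so small that $C\rho_0^2\le\epsilon$ and $\varphi\le(1+\epsilon)d^2$ on $B(x,\rho_0)$. Integrating over the level sets of the radial weight gives
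\[1=\int_Xu\ge\int_{B(x,\rho_0)}v\,e^{-m(1+\epsilon)d^2}\ge e^{-\epsilon}u(x)\int_{|z|<\rho_0}e^{-m(1+\epsilon)|z|^2}\frac{d\mathrm{Leb}}{\pi^n}.\]
The last integral is asymptotic to $(m(1+\epsilon))^{-n}$, which proves \eqref{eq:sharp}.

Let $\nu_m$ be the volume of the set where $\tilde\Theta_m$ has rank less than $r$. Then
\[P(m)=\int_X\tr\tilde\Theta_m\le(1+o(1))m^n(r\Vol(X)-\nu_m).\]
Since $P(m)\sim r\Vol(X)m^n$, we get $\nu_m\to0$.

It remains to show that $\Theta_m(x)$ has rank $r$ at almost every $x$ where $\tilde\Theta_m(x)$ does. By \eqref{eq:sup} and Fatou's lemma, for almost every such $x$ there is a subsequence along which $|\phi_j^*\tilde s_j(x)|\le C|s|$ for all $s$. By the rank assumption, each $v\in E_j(m)_x$ equals $s_j(x)$ for some $s$ with $|s|\le C|\tilde v|$. So $|\phi_j^*\tilde v|\le C|\tilde v|$ for all $v$. For $1\le p<N$, moving one factor $\phi_a$ across the inner product gives
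\[|\phi_j^pv|^2\le C|\phi_j^*\phi_j^pv|\,|\phi_j^{p-1}v|\le C|\tilde v|\,|\phi_j^{p-1}v|.\]
If $|\tilde v|=1$ and $|v|$ were small, then by induction all the $|\phi_j^pv|$ would be small, which is absurd. So $h_j\ge c\tilde h_j$ at $x$ along the subsequence, and $\Theta_m(x)\ge c\tilde\Theta_m(x)$. The proof for $\Theta'_m$ is the same.
\end{proof}

\subsection{The limit sheaf}
For $s\in V_m$ and $\xi\in V'_l$, the holomorphic sections
\[\langle\xi_j,s_j\rangle\in H^0(L^{l+m}),\qquad\langle\xi_j,\phi_js_j\rangle\in H^0(M^*\otimes L^{l+m})\]
are bounded, by \eqref{eq:sup} and its dual. So we may assume that they all converge, and we denote the limit of the first by $\langle\xi,s\rangle$. Put $\cV_m=V_m\otimes L^{-m}$ and $\cV'_m=(V'_m)^*\otimes L^m$. For $l=m$ the two pairings are morphisms
\[\Xi_{m,j}\colon\cV_m\to\cV'_m,\qquad\Phi_{m,j}\colon M\otimes\cV_m\to\cV'_m,\]
with limits $\Xi_m$ and $\Phi_m$. The image of $\Xi_{m,j}$ is $E_j$, and the image of its transpose is $E_j^*$.

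\begin{lemma}\label{lem:frames}
Suppose $\Xi_m$ has rank $r$ at $x$. Then there are a ball $\Omega\ni x$ and $s^1,\dots,s^r\in V_m$ such that, for large $j$, the $s^b_j$ are a frame of $E_j(m)$ on $\Omega$. In this frame $C^{-1}\le h_j\le\tilde h_j\le C$. Moreover $\phi_j$, and all the sections $s_j$ and $\xi_j$ of any level, converge uniformly on $\Omega$.
\end{lemma}
\begin{proof}
Choose $s^b\in V_m$ and $\xi^a\in V'_m$ such that the matrix $(\langle\xi^a,s^b\rangle)$ is invertible near $x$. The matrices $(\langle\xi_j^a,s_j^b\rangle)$ then have bounded inverses on some $\Omega$. As $E_j$ is torsion-free of rank $r$, the $s^b_j$ are a frame. This frame is bounded for $\tilde h_j$. Its dual frame is a bounded combination of the $\xi^a_j$, so is bounded for $h_j^*$. All the coordinates in question are determined by the pairings, and so converge.
\end{proof}

By Proposition \ref{prop:rank} there are a level $l$ and a point at which the forms converge and both $\Theta_l$ and $\Theta'_l$ have rank $r$. At this point the evaluation maps of $V_l$ and $V'_l$ are surjective, with $r$-th singular values bounded below. Hence $\Xi_l$ has rank $r$ there, and so on a dense Zariski open set.

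For every $m$, the pairing with $V'_l$ gives a linear map $V_m\to H^0(\cV'_l(m))$. This map is injective. Indeed, if $s$ is in the kernel then $|\tilde s_j|\to0$ on a Zariski open set by Lemma \ref{lem:frames}, so $|s|^2=\int|\tilde s_j|^2\to0$ by dominated convergence. Viewing $V_m$ as a subspace of $H^0(\cV'_l(m))$, we have
\[H^0(L^p)\cdot V_m\subset V_{m+p},\]
because multiplying $s_j$ by a fixed section of $L^p$ gives a sequence of bounded norm.

Let $G\subset\cV'_l$ be the subsheaf generated by all the $V_m\otimes L^{-m}$. It is torsion-free, and finitely many levels suffice to generate it. By Serre vanishing, for $m\gg0$ every section of $G(m)$ is a sum of products of sections of powers of $L$ with elements of those levels. Therefore $H^0(G(m))=V_m$ for $m\gg0$, and $G$ has Hilbert polynomial $P$. In the same way we obtain a torsion-free sheaf $G'$ with Hilbert polynomial $P'$ and $H^0(G'(m))=V'_m$ for $m\gg0$.

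Now fix $m$ so large that these equalities hold, and that $V_m$ and $V'_m$ generate $G(m)$ and $G'(m)$, as well as their $1$-jets on the locally free loci. We drop $m$ from the notation. Both $\im\Xi$ and $G$ are torsion-free quotients of $\cV$. They agree on a ball given by Lemma \ref{lem:frames} at level $l$, where each is the image of the limiting evaluation map. Hence $\im\Xi=G$, and likewise $\im\Xi^t=G'$.

Consider the pairs in $\Hom(\cV,\cV')\times\Hom(M\otimes\cV,\cV')$ for which the first morphism and its transpose have images with Hilbert polynomials $P$ and $P'$. They form a locally closed subset, which we give the reduced structure. Over it the two universal cokernels are flat. So the kernels and images are also flat, and commute with base change.

Let $T$ be the locus where the second morphism induces a Higgs field on the image of the first. It is closed in this subset, being defined by the vanishing of two morphisms with flat targets. It contains the points $t_j=(\Xi_j,\Phi_j)$, and hence their limit $t_\infty=(\Xi,\Phi)$. The universal image $\cE$ on $X\times T$ thus exhibits $(E_j,\phi_j)$ as converging to a twisted Higgs sheaf $(G,\psi)$.

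\begin{lemma}\label{lem:fullrank}
The morphism $\Xi$ has rank $r$ at every point of $U:=X\setminus\Sing G$.
\end{lemma}
\begin{proof}
Work on the open subset of $X\times T$ where $\cE$ is locally free. By flatness it contains $U\times\{t_\infty\}$. There $\cE^*$ is a subbundle of $\cV^*$ containing the image of the universal transpose. Let $\mathcal C$ be the quotient of $\cE^*$ by this image. Locally $\mathcal C$ is a direct summand of the cokernel of the transpose, so it is flat over $T$. Its support therefore has open image in $T$. This image contains no $t_j$, because $\im\Xi_j^t=E_j^*$. So it does not contain $t_\infty$, which says that $\Xi^t$ maps onto the subbundle $G^*$ over $U$.
\end{proof}

\subsection{The limit metric}
By Lemmas \ref{lem:frames} and \ref{lem:fullrank}, the $h_j$ converge almost everywhere on $U$ to a measurable metric $h$ on $G$. This metric and its inverse are locally bounded. Apply Lemma \ref{lem:sub}(3) to \eqref{eq:plus} and \eqref{eq:minus}, with $W=\cO$ and $A=L^m$. For $s\in V_m$ and $\xi\in V'_m$ we obtain, on $U$,
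\begin{equation}\label{eq:twosided}
\begin{split}
\Delta|s|^2+(K_A+\tau)|s|^2&\ge([\psi,\psi^*]s,s),\\
\Delta|\xi|^2+(K_A-\tau)|\xi|^2&\ge([\psi^t,\psi^{t*}]\xi,\xi).
\end{split}
\end{equation}

\begin{lemma}\label{lem:regular}
Let $(F,\psi)$ be a twisted Higgs bundle on a ball, and let $h$ be a measurable metric which is bounded with bounded inverse. Suppose \eqref{eq:twosided} holds for $s$ and $\xi$ in finite dimensional spaces of holomorphic sections of $F\otimes A$ and $F^*\otimes A$ that generate $1$-jets. Then $h$ agrees almost everywhere with a smooth solution of \eqref{eq:hitchin}.
\end{lemma}
\begin{proof}
The functions $|s|^2$ and $|\xi|^2$ are bounded, with Laplacian bounded below. Such a function lies in $W^{1,2}_{loc}$ and its Laplacian is a measure. It also has an upper semicontinuous representative, for which every point is a Lebesgue point. Hence the matrix $H$ of $h$ has a Lebesgue value everywhere, and both $H$ and $H^{-1}$ are upper semicontinuous as hermitian forms. Inversion reverses order, so $H$ is continuous.

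It follows that
\[K_h=-H^{-1}\left(\Delta H-\varphi^{a\bar b}\,\partial_{\bar b}H\,H^{-1}\partial_aH\right)\]
is a well defined matrix of measures. By mollification, \eqref{eq:bochner} and $K_{h^*}=-K_h^t$ remain valid. Write $\tau\Id-K_h-[\psi,\psi^*]=Y\nu$ and $dV=g\nu$, for a positive measure $\nu$ and densities $Y$ and $g$. Then \eqref{eq:twosided} says that at $\nu$-almost every point
\[(Ys,s)+g|\nabla s|^2\ge0,\qquad-(Y^t\xi,\xi)+g|\nabla\xi|^2\ge0,\]
where the gradient terms are absent if $g=0$. By taking countable dense sets, this holds for all $s$ and $\xi$ simultaneously. At a given point we can prescribe the values of $s$ and $\xi$ while making the gradient terms vanish. So $Y=0$.

Thus $H$ is a continuous $W^{1,2}$ weak solution of a system $\Delta H=q(x,H,\nabla H)$, with $q$ smooth and quadratic in $\nabla H$. Such solutions are smooth, by the same classical theorem that applies to continuous weakly harmonic maps \cite{Jo,LU}.
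\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compact}(1)]
We now know that $h$ is a smooth solution on $U$. Work in the frames of Lemma \ref{lem:frames}, and let $\bar h$ be a limit point of $h_j(x_j)$, where $x_j\to x\in U$. Lemma \ref{lem:sub}(2), applied to $|s_j|^2$ and to $|\xi_j|^2$, gives $\bar h\le h(x)$ and $\bar h^{-1}\le h(x)^{-1}$. So $\bar h=h(x)$, and the convergence is locally uniform.
\end{proof}

\subsection{Extension, polystability and uniqueness}

\begin{lemma}\label{lem:remove}
Let $Z$ be an analytic subset of codimension at least two in a ball. Let $\sigma$ be a holomorphic section of a hermitian bundle on the complement of $Z$. Suppose that $(K\sigma,\sigma)\le C|\sigma|^2$, and that $|f\sigma|$ is bounded for some holomorphic $f\not\equiv0$. Then $|\sigma|$ is locally bounded near $Z$.
\end{lemma}
\begin{proof}
By \eqref{eq:bochner}, the function $w=\log(1+|\sigma|^2)$ satisfies $\Delta w\ge-C$ off $Z$. It lies in $L^3_{loc}$, because $\log|f|$ does. The $\epsilon$-neighbourhood of $Z$ has locally volume $O(\epsilon^4)$. So there are cut-off functions, vanishing near $Z$ and tending to $1$, whose first and second derivatives tend to zero in $L^{3/2}_{loc}$. Hence $\Delta w\ge-C$ across $Z$, and $w$ is locally bounded above.
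\end{proof}

The same cut-off functions show that an inequality $\Delta u\ge g$ between bounded functions extends across $Z$.

\begin{lemma}\label{lem:unique}
Suppose a reflexive twisted Higgs sheaf $(F,\psi)$ has a hermitian metric solving \eqref{eq:hitchin}. Then it is slope polystable, and the metric is unique up to an automorphism of $(F,\psi)$.
\end{lemma}
\begin{proof}
This is the usual Bochner argument. Suppose that $\sigma$ is a holomorphic section of a hermitian bundle with Higgs field $\Psi$, defined off a subvariety of codimension at least two. Assume that $\sigma$ locally satisfies the growth condition of Lemma \ref{lem:remove}, that $\Psi\sigma=0$, and that $K+[\Psi,\Psi^*]=-c$ for a constant $c\ge0$. Then
\[\Delta|\sigma|^2=|\nabla\sigma|^2+|\Psi^*\sigma|^2+c|\sigma|^2.\]
So $|\sigma|^2$ is bounded and subharmonic on $X$. It is therefore constant, and all three terms vanish.

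Let $F'\subset F$ be saturated and invariant, with rank $p$ and $\mu(F')\ge\mu(F)$. Give $\det F'$ a metric of mean curvature $p\tau+c$, where $c\Vol(X)=p(\mu(F')-\mu(F))$. The natural section $\sigma$ of $\Lambda^pF\otimes(\det F')^{-1}$ is killed by the induced Higgs field. Locally it has a nonzero holomorphic multiple which is a sum of products of sections of $F$, so the growth condition holds. Hence $c=0$, and $F'$ is preserved by $\nabla$ and $\psi^*$. The orthogonal projection onto $F'$ is then holomorphic and commutes with $\psi$, and it extends by reflexivity. Polystability follows by induction on the rank.

Given two solutions $h$ and $h'$, take for $\sigma$ the identity map $(F,h)\to(F,h')$. Then $(h^{-1}h')^{1/2}$ is parallel and commutes with $\psi$. It is the required automorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compact}(2)]
By \eqref{eq:sup}, local sections of $G$ are bounded for $\tilde h$. If $s$ is a local section of $G^{**}$, then $fs\in G$ for some holomorphic $f\not\equiv0$. By \eqref{eq:hitchin} and Lemma \ref{lem:NH},
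\[(K\tilde s,\tilde s)\le C|\tilde s|^2+|\psi\tilde s|^2\le C'|\tilde s|^2.\]
So $\tilde s$ is bounded, by Lemma \ref{lem:remove}. The same argument with $G'\subset G^*$ shows that local sections of $G^*$ are bounded.

Now consider a point of $\Sing G$ where $G^{**}$ is free. Near it, $h$ and its inverse are bounded. The inequalities \eqref{eq:twosided} hold on $U$ for all local sections by \eqref{eq:bochner}, and they extend across $\Sing G$. By Lemma \ref{lem:regular}, $h$ is smooth near this point. So $h$ is a hermitian metric on $G^{**}$, and Lemma \ref{lem:unique} applies.
\end{proof}

\section{Interior Regularity of Balanced Metrics}\label{sec:smooth}

In this section each $h_j$ is balanced. We work on a coordinate ball $\Omega\subset U$ of radius at most $1$, as in Lemma \ref{lem:frames}, with a fixed frame $e$ of $L$. Let $H=H_j$ be the matrix of $h_j$ in the frame $s_j^be^{-m}$, and drop the index $j$. We shall use three facts:
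\begin{itemize}
\item $H$ converges uniformly to a continuous positive definite matrix;
\item the holomorphic matrices of $\phi$ converge;
\item the sections $s^b$ are bounded on the whole of $X$.
\end{itemize}
All estimates are uniform on compact subsets of $\Omega$, and $\nabla$ now denotes coordinate derivatives.

\subsection{Localization}
Put $\hat H=k^nHB_k^{-1}$. The extremal property of the Bergman function reads
\begin{equation}\label{eq:extremal}
v^*\hat H(x)v=k^ne^{k\varphi(x)}\min\{\|t\|^2:t\in H^0(E(k)),\ t(x)=ve^k\}.
\end{equation}
The balanced condition reads
\begin{equation}\label{eq:hatH}
\hat H=H+k^{-1}f_k(x,H),
\end{equation}
where the $f_k$ are bounded in $C^\infty$ on compact sets of pairs $(x,H)$.

We have $\hat H^{-1}=k^{-n}e^{-k\varphi}\sum t_it_i^*$, where the $t_i$ are the coefficient vectors of an orthonormal basis, and this matrix is bounded. On a ball of radius $k^{-1/2}$ we may absorb the linear part of $k\varphi$ into the $t_i$ and apply Cauchy's estimates. This bounds the derivatives of $\hat H$, and then \eqref{eq:hatH} gives
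\begin{equation}\label{eq:crude}
|\nabla^\ell H|\le C_\ell k^{\ell/2}.
\end{equation}

Let $R=(\log k)^2$ and $\mathbb B=\{|z|<R\}\subset\CC^n$. Let $\gamma$ be the probability measure on $\mathbb B$ proportional to $e^{-|z|^2}d\mathrm{Leb}$. Choose a smooth matrix $A(x)$ which takes the standard hermitian form to $(\varphi_{a\bar b}(x))$, and put
\[y=x+k^{-1/2}A(x)z.\]
By Taylor's theorem there is a holomorphic quadratic polynomial $p(z)$, with $p(0)=0$, such that
\[k^ne^{k\varphi(x)-k\varphi(y)}dV(y)=|e^{-p(z)}|^2(1+\vartheta)\,\gamma,\qquad\vartheta=k^{-1/2}\vartheta_1+k^{-1}\vartheta_2.\]
Here $\vartheta_1(x,z)$ is odd in $z$. Both $\vartheta_i$, and all their $x$-derivatives, are $O(1+|z|^6)$ on $\mathbb B$. Put $W(x,z)=(1+\vartheta)H(y)$, and define a hermitian matrix $\mathcal S(x)$ by
\[v^*\mathcal Sv=\min\left\{\int f^*Wf\,\gamma\ :\ f\colon\mathbb B\to\CC^r\text{ holomorphic},\ f(0)=v\right\}.\]

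\begin{lemma}\label{lem:local}
We have $\hat H=\mathcal S+O(k^{-\infty})$ in every $C^\ell$-norm.
\end{lemma}
\begin{proof}
Both sides have polynomially bounded derivatives, so by interpolation it is enough to treat $\ell=0$. Restricting sections in \eqref{eq:extremal} gives $\hat H\ge\mathcal S$.

Conversely, let $f$ be the minimiser for a unit vector $v$. Then $\int g^*Wf\,\gamma=g(0)^*\mathcal Sv$ for all holomorphic $g\in L^2(\gamma)$. We show that $f$ decays, by a weighted estimate of Agmon type. Let $\kappa=\epsilon(1+|z|^2)^{1/2}$ and $I=\int e^\kappa|f|^2\gamma$. Since $\kappa$ is convex, H\"ormander's estimate on $\mathbb B$ gives $u$ with
\[\bar\partial u=\bar\partial(e^\kappa f),\qquad\int|u|^2e^{-\kappa}\gamma\le C\epsilon^2I.\]
The function $g=e^\kappa f-u$ is holomorphic and $\int|g|^2e^{-\kappa}\gamma\le CI$, so $|g(0)|\le CI^{1/2}$. Therefore
\[C^{-1}I\le\int e^\kappa f^*Wf\,\gamma=g(0)^*\mathcal Sv+\int u^*Wf\,\gamma\le CI^{1/2}+C\epsilon I.\]
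For a small fixed $\epsilon$ this gives $I\le C$. So the integral of $|f|^2\gamma$ over $|z|>R/2$ is $O(k^{-\infty})$.

Let $\eta$ be a cut-off function on $\mathbb B$, equal to $1$ for $|z|\le R/2$. Measure squared norms with the factor $k^ne^{k\varphi(x)}$. Then the sections $\eta f_be^pe^{k-m}$ of the \emph{line bundle} $L^{k-m}$ have $\bar\partial$ of norm $O(k^{-\infty})$. H\"ormander's estimate on $X$ corrects them to holomorphic sections $\sigma_b$. The corrections are $O(k^{-\infty})$ in $L^2$. They are holomorphic for $|z|<R/2$, so they are also $O(k^{-\infty})$ at $x$. Since the $s^b$ are bounded on $X$, the section $\sum\sigma_bs^b$ of $E(k)$ has squared norm at most $v^*\mathcal Sv+O(k^{-\infty})$. Its value at $x$ is $(v+O(k^{-\infty}))e^k$, and \eqref{eq:extremal} completes the proof.
\end{proof}

Let $\Pi$ be the orthogonal projection of $L^2(\gamma)\otimes\CC^r$ onto the holomorphic functions that vanish at $0$. It kills constants. Put $D=W-H(x)$. Completing the square gives $\mathcal S=\int W\gamma-\mathcal N$, where
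\[v^*\mathcal Nv=\left\langle(\Pi W\Pi)^{-1}\Pi Dv,\ \Pi Dv\right\rangle_{L^2(\gamma)}.\]
For a matrix $A$ set
\[F(x,A)=\int\left(H(x+k^{-1/2}Az)-H(x)\right)\gamma.\]
By Lemma \ref{lem:local} and \eqref{eq:hatH}, the balanced condition takes the form
\begin{equation}\label{eq:nonlocal}
F(x,A(x))=\mathcal N-\int\vartheta H(y)\,\gamma+k^{-1}f_k(x,H)+O(k^{-\infty}).
\end{equation}
This is a discrete equation of harmonic map type. The left hand side is a discrete Laplacian, and $\mathcal N$ is quadratic in a discrete gradient.

\subsection{Growth of derivatives}

\begin{proposition}\label{prop:subpoly}
For all $\ell$ and all $\epsilon>0$ we have $|\nabla^\ell H|=O(k^\epsilon)$.
\end{proposition}
\begin{proof}
Let $\alpha_\ell$ be the infimum of those $\alpha\ge0$ such that $\|H\|_{C^\ell}=O(k^\alpha)$ on every compact subset of $\Omega$. Then $\alpha_0=0$, and $\alpha_\ell\le\ell/2$ by \eqref{eq:crude}. By interpolation the sequence $\alpha_\ell$ is convex, so its increments increase to a finite limit $\delta$. Suppose that $\delta>0$.

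\emph{Step 1: choice of scale.} Fix $\ell\ge3$ and $0<\epsilon<\delta/4$ with $\alpha_\ell-\epsilon\ge\frac34\delta\ell$. For a ball $\Omega'\Subset\Omega$, let $x_0$ maximise $\operatorname{dist}(x,\partial\Omega')|\nabla^\ell H(x)|^{1/\ell}$. Put $\rho=\operatorname{dist}(x_0,\partial\Omega')$ and $\lambda=|\nabla^\ell H(x_0)|^{1/\ell}$. For suitable $\Omega'$, we have $(\rho\lambda)^\ell\ge k^{\alpha_\ell-\epsilon}$ along a subsequence. Thus
\[k^{3\delta/4}\le\rho\lambda\le\lambda\le Ck^{1/2}.\]
In particular $\rho$ is much larger than both $\lambda^{-1}$ and $k^{-1/2}R$. On $B(x_0,\rho/3)$ we have
\begin{equation}\label{eq:scale}
|\nabla^\ell H|\le(2\lambda)^\ell,\qquad|\nabla^iH|=o(\lambda^i)\ \ (1\le i<\ell),\qquad|\nabla^{\ell+1}H|=o(\lambda^{\ell+2}).
\end{equation}
The first estimate holds on $B(x_0,\rho/2)$ by the choice of $x_0$. The second follows by interpolation, because the oscillation of $H$ on balls of radius $\lambda^{-1}$ tends to zero. For the third, note that $|\nabla^{\ell+1}H|\le Ck^{\alpha_\ell+\delta+\epsilon}\le Ck^{\delta+2\epsilon}\lambda^\ell$ and $\lambda^2\ge k^{3\delta/2}$.

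\emph{Step 2: the right hand side.} Denote the right hand side of \eqref{eq:nonlocal} by $\mathcal R$. We claim that on $B(x_0,\rho/4)$
\begin{equation}\label{eq:RHS}
|\nabla^{\ell-1}\mathcal R|=o(k^{-1}\lambda^{\ell+1}),\qquad|\nabla^\ell\mathcal R|=o(\lambda^\ell).
\end{equation}
For $i\le\ell$, the $i$-th $x$-derivatives of $W$ and $D$ are $O(\lambda^i)$ in the sup norm. So those of $(\Pi W\Pi)^{-1}$ are $O(\lambda^i)$ in the operator norm. For $i<\ell$ we also have
\[\|\partial_x^iD\|_{L^2(\gamma)}\le Ck^{-1/2}\left(\sup|\nabla^{i+1}H|+\lambda^i\right).\]
This is $O(k^{-1/2}\lambda^{i+1})$, and it is $o(k^{-1/2}\lambda^{i+1})$ if $i\le\ell-2$. When $\mathcal N$ is differentiated at most $\ell$ times, one of its two factors $D$ receives at most $\ell-2$ derivatives. Since $k^{-1/2}\lambda\le C$, this proves \eqref{eq:RHS} for $\mathcal N$.

Because $\vartheta_1$ is odd,
\[\int\vartheta H(y)\gamma=k^{-1}H(x)\int\vartheta_2\gamma+\int\vartheta\,(H(y)-H(x))\gamma.\]
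This term and $k^{-1}f_k(x,H)$ have derivatives $O(k^{-1}\lambda^\ell)$ of order $\ell-1$, and $O(k^{-1/2}\lambda^\ell)$ of order $\ell$. The claim follows.

\emph{Step 3: freezing the coefficients.} For $b\ge1$ we have
\[|\partial_x^a\partial_A^bF|\le Ck^{-b/2}\sup|\nabla^{a+b}H|,\qquad|\partial_x^a\partial_AF|\le Ck^{-1}\sup|\nabla^{a+2}H|,\]
the second because $\int z\,\gamma=0$. So the derivatives of $F(x,A(x))-F(x,A(x_0))$ of order $\ell-1$ are bounded by $Ck^{-1}(\lambda^\ell+|x-x_0|\sup|\nabla^{\ell+1}H|)$. Those of order $\ell$ are $O(k^{-1/2}\lambda^\ell)$ at $x_0$.

Multiply $H$ by a fixed cut-off function equal to $1$ near $\overline{\Omega'}$. Let $\Gamma$ be convolution with the law of $k^{-1/2}A(x_0)z$, where $z$ is an untruncated Gaussian. Put $w=H-\Gamma H$, which equals $-F(\cdot,A(x_0))+O(k^{-\infty})$ on $\Omega'$. By \eqref{eq:scale} and \eqref{eq:RHS},
\[|\nabla^{\ell-1}w(x)|\le o(k^{-1}\lambda^{\ell+1})(1+\lambda|x-x_0|)\ \text{ on }B(x_0,\rho/4),\qquad|\nabla^\ell w(x_0)|=o(\lambda^\ell).\]

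\emph{Step 4: the contradiction.} Let $J=\lceil k/\lambda^2\rceil$, so that $J/k$ is comparable to $\lambda^{-2}$. We have
\[H=\Gamma^JH+w+\sum_{i=1}^{J-1}\Gamma^iw.\]
For $1\le i\le J$, the operator $\Gamma^i$ is convolution with a Gaussian of width $(i/k)^{1/2}\le C/\lambda$. Differentiate $\ell$ times at $x_0$, placing one derivative on each Gaussian. The complement of $B(x_0,\rho/4)$ contributes $O(k^{-\infty})$, by \eqref{eq:crude} and $\rho\lambda\ge k^{3\delta/4}$. We obtain
\[\lambda^\ell\le\lambda\,o(\lambda^{\ell-1})+o(\lambda^\ell)+\sum_{i=1}^{J-1}(k/i)^{1/2}\,o(k^{-1}\lambda^{\ell+1})=o(\lambda^\ell).\]
This is a contradiction. Hence $\delta=0$, and every $\alpha_\ell$ vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compact}(3)]
By Proposition \ref{prop:subpoly} we may Taylor expand \eqref{eq:nonlocal}. Up to errors $O(k^{-1/4})$,
\[kF(x,A(x))=\Delta H,\qquad k^{1/2}D=\nabla H\cdot Az+\vartheta_1H,\qquad(\Pi W\Pi)^{-1}=H^{-1},\]
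and $k\int\vartheta H(y)\gamma=\int(\vartheta_2H+\vartheta_1\nabla H\cdot Az)\gamma$. Therefore
\[\Delta H=q_k(x,H,\nabla H)+\mathsf e_k.\]
Here $q_k$ is a polynomial of degree two in $\nabla H$, whose coefficients are bounded in $C^\infty$ as functions of $(x,H)$. The error $\mathsf e_k$ is $O(k^{-1/4})$ and its derivatives are $O(k^\epsilon)$, so it tends to zero in $C^\infty$ by interpolation.

Suppose that $\operatorname{dist}(x,\partial\Omega')|\nabla H(x)|$ were unbounded for some ball $\Omega'\Subset\Omega$. Rescale by $|\nabla H|$ at a maximum point. This gives functions on the unit ball with bounded gradient and bounded Laplacian. Their gradients have norm $1$ at the origin, while their oscillation tends to zero. This contradicts the interior $C^{1,1/2}$ estimate. So $\nabla H$ is locally bounded, and elliptic bootstrapping bounds all higher derivatives.
\end{proof}

\section{Identification of the limit}\label{sec:identify}

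\subsection{Comparing two flat limits}

\begin{lemma}\label{lem:langton}
Suppose that $(E_j,\phi_j)$ converges both to $(E,\phi)$ and to $(G,\psi)$. Then there are filtrations by invariant subsheaves
\[0=E^0\subset\dots\subset E^p=E,\qquad G=G^0\supset\dots\supset G^p=0,\]
and isomorphisms $E^i/E^{i-1}\simeq G^{i-1}/G^i$ that respect the Higgs fields.
\end{lemma}
\begin{proof}
Over the product of the two bases, the scheme of isomorphisms between fibres is of finite type. The closure of its image contains the pair of limit points. So there are flat families $\cE$ and $\cG$ over a discrete valuation ring, with special fibres $E$ and $G$ and with the same generic fibre. Let $t$ be a uniformizer. Let $E^i$ be the image of $\cE\cap t^{-i}\cG$ in $\cE/t\cE$, and let $G^i$ be the image of $t^{i+1}\cE\cap\cG$ in $\cG/t\cG$. These filtrations are finite. Both $E^i/E^{i-1}$ and $G^{i-1}/G^i$ are isomorphic to
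\[(t^i\cE\cap\cG)\big/\left((t^{i+1}\cE\cap\cG)+(t^i\cE\cap t\cG)\right).\]
It remains to shift the indices.
\end{proof}

Put $\delta(F)=\deg F-\mu(E)\rk F$. Let $\mathcal A$ be the category of coherent sheaves $F$ with a Higgs field, possibly having torsion, such that $\delta(F)=0$ and $\delta\le0$ on all invariant subsheaves. This category is abelian. Call a sheaf \emph{small} if its support has codimension at least two. The torsion of an object of $\mathcal A$ is small. So every object has a \emph{series}, by which we mean a filtration each of whose quotients $Q$ is either small, or torsion-free and slope stable of slope $\mu(E)$. To a series we attach
\[\bigoplus_{Q\text{ stable}}Q^{**}\qquad\text{and}\qquad\sum_{Q\text{ stable}}[Q^{**}/Q]-\sum_{Q\text{ small}}[Q].\]
A nonzero subobject of a stable $Q$ has small quotient, so these two invariants are unchanged by refinement. By Schreier's theorem they do not depend on the series. They are therefore additive in exact sequences. For $E$ they are $(\Gr E)^{**}$ and $\cZ(E)$.

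Say that $F\in\mathcal A$ is \emph{regular at $x$} if it has a series all of whose quotients are free (possibly zero) at $x$. This property is preserved by extensions. We shall use that $\operatorname{Ext}^1_{\cO_x}(Q_x,\cO_x)=0$ when $Q$ is small.

\begin{lemma}\label{lem:regsub}
Let $F$ be regular at $x$, and let $F'\subset F$ be a subobject such that $F/F'$ is torsion-free at $x$. Then $F'$ and $F/F'$ are regular at $x$.
\end{lemma}
\begin{proof}
We use induction on the length of the series. Let $Q=F/F_1$ be its last quotient, and let $Q'$ be the image of $F'$ in $Q$. There is an exact sequence
\[0\to F_1/(F'\cap F_1)\to F/F'\to Q/Q'\to0.\]
By induction, the first term and $F'\cap F_1$ are regular at $x$. If $Q'=0$ we are done. Otherwise $Q/Q'$ is small, so the sequence of stalks at $x$ splits. As $F/F'$ is torsion-free at $x$, we get $Q'=Q$ at $x$, and again we are done.
\end{proof}

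In particular, $\Sigma(E)$ is the set of points at which $E$ is not regular. So it does not depend on the choice of $\Gr E$.

\begin{proof}[Proof of Theorem \ref{thm:identify}]
Both $E$ and $G$ lie in $\mathcal A$. In Lemma \ref{lem:langton} we have $\delta(E^i)=\delta(G/G^i)=-\delta(G^i)$. By semistability both sides vanish, so these are filtrations in $\mathcal A$. Hence $E$ and $G$ have the same invariants. Since $G^{**}$ is polystable, those of $G$ are $G^{**}$ and $[G^{**}/G]$.

Suppose that $E$ is regular at $x$. We show by descending induction that $E^i$ and $G^i$ are too, the case $i=p$ being clear. Consider
\[0\to G^i\to G^{i-1}\to E^i/E^{i-1}\to0.\]
The torsion of the last term is small. As $G^i$ is free at $x$, this torsion lifts to $G^{i-1}$ at $x$, and so vanishes there. By Lemma \ref{lem:regsub}, $E^{i-1}$ and $E^i/E^{i-1}$ are regular at $x$. Hence so is $G^{i-1}$, which completes the induction. By symmetry $\Sigma(E)=\Sigma(G)$. Finally $\Sigma(G)=\Sing G$, as one sees by intersecting $G$ with the partial sums of the stable summands of $G^{**}$.

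Now let the $h_j$ be balanced. Choose a smooth splitting of $\cV\to G$ over $U$, and compose it with $\cV\to E_j$. On each compact subset of $U$ this gives isomorphisms $G\to E_j$ for large $j$, which tend to the identity in our frames. By Theorem \ref{thm:compact}(3), their unitary parts are gauge transformations under which the connections and Higgs fields converge smoothly. Thus every subsequence has a further subsequence that converges modulo gauge on $X\setminus\Sigma(E)$. By Lemma \ref{lem:unique} all the limits are isomorphic, so the whole sequence converges.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fixed}]
The first two assertions follow from Proposition \ref{prop:exist} and Theorem \ref{thm:identify}, applied to a constant sequence. Let $(E,\phi)$ be slope stable, so that $U=X\setminus\Sing E$. Along a subsequence, \S\ref{sec:limits} provides embeddings $\iota_j\colon E\to\cV'$ with image $\cE_{t_j}$. We may assume that $\iota_j/\|\iota_j\|$ converges to some $\iota\ne0$ in the finite dimensional space $\Hom(E,\cV')$.

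By Lemma \ref{lem:fullrank}, the $\cE_{t_j}$ converge over $U$ to $G$ as subbundles of $\cV'$. So $\iota$ gives a nonzero morphism $E^{**}\to G^{**}\simeq E^{**}$ of stable twisted Higgs sheaves, which must be an isomorphism. Hence $\|\iota_j\|^{-2}h_j\to\iota^*h$ in $C^\infty_{loc}(U)$. The solution on $E^{**}$ is unique up to scale. So if we normalise $\det h_k$ at one point of $U$, the whole sequence converges.
\end{proof}

\subsection{Bubbling on surfaces}
As for instantons (compare \cite{Li,SW}), the cycle $\cZ(E)$ records the charge that is lost in the limit.

\begin{proposition}\label{prop:charge}
In Theorem \ref{thm:identify}, suppose that $n=2$, that the $E_j$ are locally free, and that the $h_j$ are balanced. Let $h$ be the solution on $(\Gr E)^{**}$. If $\Omega$ is a small closed ball about $x\in\Sigma(E)$, then
\[\lim_{j\to\infty}\int_\Omega\ch_2(h_j)=\int_\Omega\ch_2(h)-\operatorname{mult}_x\cZ(E).\]
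\end{proposition}
\begin{proof}
It suffices to work along a subsequence as in \S\ref{sec:limits}. The kernel $\mathcal K$ of $\cV\to\cE$ is flat, and its fibres are reflexive sheaves on a surface. So it is locally free. The smooth splitting used above identifies $\cE_t$ with $G^{**}$ over $\partial\Omega$, for $t$ near $t_\infty$. Thus $[\mathcal K_t\to\cV]-[G^{**}]$ defines a class in $K(\Omega,\partial\Omega)$ which is locally constant in $t$.

At $t_\infty$ this is minus the class of $G^{**}/G$, so its Chern character is $-\operatorname{mult}_x\cZ(E)$. At $t_j$ its Chern character is $\int_\Omega(\ch_2(h_j)-\ch_2(h))$ plus a Chern--Simons term on $\partial\Omega$. This last term tends to zero by smooth convergence.
\end{proof}

\begin{example}\label{ex}
Take $X=\mathbb P^1\times\mathbb P^1$ with $L=\cO(1,2)$ and $\phi=0$, and let $A=\cO(1,-2)$. Since $H^2(A^2)=0$, for any point $x$ there is a locally free extension
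\[0\to A\to E\to A^{-1}\otimes I_x\to0.\]
The outer terms have slope zero, with Hilbert polynomials $2k^2+3k-2$ and $2k^2+3k-1$. No line bundle of slope zero maps nontrivially to $A^{-1}\otimes I_x$. So $E$ is Gieseker stable, and it is not slope polystable. It has balanced metrics at all large levels, but no Hermitian--Einstein metric. Away from $x$, the balanced connections converge smoothly to the reducible solution on $A\oplus A^{-1}$, and exactly one unit of charge concentrates at $x$.
\end{example}

\appendix
\section{Globally Generated Twists}\label{app}

Suppose $M$ is globally generated, and give it the quotient metric induced by the inner product on $H^0(M)$ used in \cite{GFR}. We check that the balanced metrics of that paper then satisfy Definition \ref{def:balanced}. So our theorems apply to them, without the convergence and ``weakly geometric'' hypotheses of \cite[Theorem 1.4]{GFR}.

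An orthonormal basis of $H^0(M)$ turns $\phi$ into global endomorphisms $\phi_a$ of $E$, with $[\phi,\phi^*]=\sum[\phi_a,\phi_a^*]$. Let $\alpha_a$ be the induced endomorphisms of $V=H^0(E(k))$. Given an inner product $g$ on $V$, put $Y=\sum[\alpha_a,\alpha_a^*]$. Let $\pi_x$ be the orthogonal projection whose kernel consists of the sections vanishing at $x$. The balanced condition of \cite{GFR} is
\[\int_X\pi_x=\chi^{-1}(\Id+cY)\]
for a certain $c>0$. The kernel of $\pi_x$ is preserved by each $\alpha_a$, so
\[\tr(\pi_xY)=-\sum_a|(\Id-\pi_x)\alpha_a\pi_x|^2\le0.\]
On the other hand, the integral of $\tr(\pi_xY)$ is $\chi^{-1}c\tr Y^2\ge0$. Hence $Y=0$, and each $\alpha_a$ commutes with each $\pi_x$. For the quotient metric $h_g$, the first statement gives $B_k=\chi\Id$. The two together give $[\phi,\phi^*]=0$. So \eqref{eq:balanced} holds.

\end{document}
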